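\documentclass[10pt,a4paper,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\begin{center}
{\bf\large Isoperimetric regions in the product of a sphere and a surface of constant curvature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that an isoperimetric region in $\Sp^2\times\Sp^2$ (with arbitrary radii), $\Sp^m\times\R^2$ or $\Sp^m\times\mathbb{H}^2$ is either a product or is bounded by a rotational sphere. The type changes at exactly one volume, up to taking complements.
\end{abstract}

\section{Introduction}

Let $m\geq2$ and $K\in\R$. Let $\Sp^m$ be the unit sphere and $X$ the complete simply connected surface of curvature $K$. Denote by $V$ and $P$ the volume and perimeter in $M:=\Sp^m\times X$. We are concerned with the problem
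\begin{equation}\label{problem}
I(v):=\inf\big\{P(E):E\subset M\text{ has finite perimeter and }V(E)=v\big\}
\end{equation}
for $0<v<V(M)$. Sets that differ by a null set or an isometry are identified.

Fix poles $o_1\in\Sp^m$ and $o_2\in X$. Write $x$ and $y$ for the distances to these poles in the two factors, and $\ell\in(0,+\infty]$ for the diameter of $X$. A \emph{tube} is a set $\{y<y_0\}$, that is, the product of $\Sp^m$ and a disc. A \emph{rotational ball} is a set
\[
\{x<x_0,\ y<Y(x)\}
\]
with smooth boundary of constant mean curvature, where $x_0\in(0,\pi)$ and the continuous function $Y:[0,x_0]\rightarrow[0,\ell)$ decreases strictly to $0$. Its boundary is an embedded $(m+1)$-sphere invariant under $O(m)\times O(2)$.

After rescaling, every product of two round $2$-spheres is covered by the following result.

\begin{theorem}\label{main1}
Let $m=2$ and $0<K\leq1$. There exists $v_*\in(0,V(M)/2)$ with the following properties:
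\begin{itemize}
\item[(i)] if $v_*<v<V(M)-v_*$ then the tube of volume $v$ is the only minimiser for (\ref{problem});
\item[(ii)] if $v<v_*$ or $v>V(M)-v_*$ then each minimiser is a rotational ball or the complement of one;
\item[(iii)] at the two remaining volumes minimisers of both kinds occur, and there are no others.
\end{itemize}
\end{theorem}

When $X$ is Euclidean or hyperbolic the sphere may have any dimension.

\begin{theorem}\label{main2}
Let $m\geq2$ and $K\leq0$. There exists $v_*\in(0,+\infty)$ with the following properties:
\begin{itemize}
\item[(i)] if $v>v_*$ then the tube of volume $v$ is the only minimiser for (\ref{problem});
\item[(ii)] if $v<v_*$ then each minimiser is a rotational ball;
\item[(iii)] if $v=v_*$ then minimisers of both kinds occur, and there are no others.
\end{itemize}
In particular, every minimiser has smooth boundary.
\end{theorem}

Classifications of this kind are known when one factor has dimension one. We refer to \cite{HH} and \cite{LEN} for $\mathbb{H}^n\times\R$, to \cite{Pedrosa} for $\Sp^n\times\R$, and to \cite{PR} for $\Sp^1\times X$. When both factors have dimension at least two, tubes are known to be optimal for large volumes in $\Sp^m\times\R^n$ \cite{Gonzalo}, \cite{RV}, and at half the total volume in a product of spheres \cite{Barthe}. For estimates on the profile of products see \cite{RuizVazquez}. Petean and Ruiz \cite{PeteanRuiz} construct rotational balls in $\Sp^m\times\R^n$ and single out these and the tubes as the shapes relevant to $I$.

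Symmetry alone does not give this dichotomy. It leaves a third candidate, a non-constant graph over the whole of $\Sp^m$, whose generating curve we call an \emph{undulary}. Such graphs really do minimise in $\Sp^1\times\R^n$ for large $n$ \cite{PR}. To our knowledge they had not been excluded for any $m\geq2$, and doing so is the main work of this paper. We do not compute $v_*$ or prove that the minimising ball of a given volume is unique. Nor do we exclude in Theorem \ref{main1} {\em (ii)} that a minimising ball occupies more than half of $M$.

We view the equation of an undulary in the manner of McGillivray \cite{McG}. He writes the curvature equation of a symmetric minimiser as a first-order linear equation for an angle function, sorts arcs by their boundary values $\pm1$, and eliminates them through comparison theorems that feed into an integral inequality. Along an undulary the cosine $q$ of the inclination satisfies
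\[
\frac{dq}{dy}+c(y)q=H-(m-1)k_1
\]
in the notation of Section 2, with $q=1$ at both smooth ends. This is his boundary value problem with data $(1,1)$, except that the principal curvature $k_1$ destroys its integrability. We prove comparison theorems for a difference of principal curvatures, a quantity also prominent in \cite{Chambers}. The integral inequality comes from the second variation, which is how undularies are excluded for $m=1$ in \cite{PR}.

Section 2 collects notation and known results. In Section 3 a minimiser is shown to be generated by one monotone arc. Section 4 contains the comparison theorems, and Section 5 uses them to show that undularies are unstable. The two theorems are deduced in Section 6.

\section{Preliminaries}

\noindent{\em Isoperimetric regions.} We represent a minimiser by an open set $E$ whose boundary is the support of its perimeter measure. The following facts are standard (see \cite{Maggi}, \cite{Morgan}, \cite{Ritore}).
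\begin{itemize}
\item[(P.1)] Minimisers exist for every volume and are bounded. The function $I$ is continuous.
\item[(P.2)] Outside a closed singular set of Hausdorff dimension at most $m-6$, empty if $m\leq5$, $\partial E$ is an analytic hypersurface of constant mean curvature $H$. Blow-ups at a boundary point subconverge to area-minimising cones, smoothly near regular points of the cone. If such a cone is a hyperplane then the point is regular.
\item[(P.3)] Let $n$ be the outer normal. The form
\[
Q(f):=\int_{\partial E}|\nabla f|^2-\big(|\mathrm{II}|^2+\mathrm{Ric}(n,n)\big)f^2
\]
is non-negative on Lipschitz functions with mean zero and compact support in the regular part. So $Q$ is not negative definite on any two-dimensional space of Lipschitz functions with such support.
\item[(P.4)] Suppose that minimisers $E_j$ have connected boundaries meeting a fixed compact set, and that $V(E_j)\rightarrow v\in(0,V(M))$. Then a subsequence converges in $L^1$ to a minimiser, and the boundaries converge in Hausdorff distance.
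\end{itemize}

We quote two further results. Let $\mathcal{U}:=\Phi'\circ\Phi^{-1}$, where $\Phi$ is the standard normal distribution function. Angle brackets denote the average over $\Sp^m$.

\begin{theorem}[\cite{Gonzalo}, \cite{RV}]\label{large}
If $K=0$ then tubes of sufficiently large volume are minimisers.
\end{theorem}

\begin{theorem}[\cite{BM}]\label{bobkov}
Let $a>0$. Suppose that $P(F)\geq a\,\mathcal{U}(V(F))$ for all $F\subset\Sp^m$, where volume and perimeter are both divided by $|\Sp^m|$. Then
\[
\big\langle\sqrt{a^2\mathcal{U}(f)^2+|\nabla f|^2}\,\big\rangle\geq a\,\mathcal{U}(\langle f\rangle)
\]
for every Lipschitz $f:\Sp^m\rightarrow[0,1]$, and by approximation for every such $f$ in $W^{1,1}$.
\end{theorem}

\noindent{\em Generating curves.} Put $\mu:=m-1$. Let $B=B(y)$ solve $B_{yy}+KB=0$ with $B(0)=0$ and $B_y(0)=1$. Define
\[
A:=\sin^\mu x,\qquad w:=AB,\qquad \sigma:=\frac{\mu}{\sin^2x},\qquad c:=\frac{B_y}{B},\qquad\tau:=-c_y=c^2+K=\frac1{B^2}.
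\]
A hypersurface invariant under $O(m)\times O(2)$ is generated by a curve in $\mathcal{R}:=(0,\pi)\times(0,\ell)$. We parametrise the curve by arc-length $s$, and a prime stands for $d/ds$. Write
\[
x'=q:=\cos\theta,\qquad y'=-p:=-\sin\theta,\qquad n=p\,\partial_x+q\,\partial_y.
\]
The area element is a constant multiple of $w\,ds$. The principal curvatures are $k:=\theta'$, then $k_1:=p\cot x$ with multiplicity $\mu$, and finally $cq$. Assume that their sum is a constant $H$, and put
\[
h:=k+\mu k_1=H-cq,\qquad D:=k-k_1.
\]
Then $mk=h+\mu D$ and $mk_1=h-D$. Differentiation gives
\begin{align}
&c'=\tau p,\qquad\tau'=2c\tau p,\qquad h'=cpk-\tau pq,\qquad k_1'=qD\cot x-pq,\label{basic}\\
&(Ap)'=Aqh,\qquad (wp)'=w(qh-cp^2)=w(Hq-c),\qquad(wk)'=wpq(\sigma-\tau).\label{flux}
\end{align}
Moreover $|\mathrm{II}|^2+\mathrm{Ric}(n,n)=\omega:=k^2+\sigma p^2+\tau q^2$. The last identity in (\ref{flux}) implies that
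\[
(wp')'+\omega wp=\sigma wp\qquad\text{and}\qquad(wq')'+\omega wq=\tau wq.
\]
Let $\psi=\psi(s)$ be Lipschitz and vanish near singular points. Integrating by parts and omitting a positive constant factor,
\begin{equation}\label{ground}
Q(p\psi)=\int wp^2(\psi'^2-\sigma\psi^2)\,ds,\qquad Q(q\psi)=\int wq^2(\psi'^2-\tau\psi^2)\,ds.
\end{equation}
There are no boundary terms, because $w$ vanishes on the sides of $\mathcal{R}$.

\section{Symmetry of minimisers}

A \emph{mirror} is the product of a totally geodesic hypersurface in one factor with the other factor. The next lemma is Hsiang's reflection argument (cf. \cite{Hutchings}).

\begin{lemma}\label{reflect}
Let $E$ be a minimiser. For suitable poles there is a minimiser $\widetilde E$, invariant under $O(m)\times O(2)$, which agrees with $E$ on a chamber cut out by $m+2$ mutually orthogonal mirrors through $(o_1,o_2)$.
\end{lemma}

\noindent{\em Proof.} Suppose that a mirror $\Pi$ bisects the volume of a minimiser. Doubling either half across $\Pi$ gives two competitors whose average perimeter is at most that of the minimiser. So both are minimisers, and the original boundary has no area in $\Pi$.

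Apply this successively to $m$ orthogonal mirrors from the first factor and two from the second, each chosen by the intermediate value theorem. This determines the poles and a minimiser $\widetilde E$ which agrees with $E$ on a chamber. The set $\widetilde E$ is invariant under the point reflection in each pole. Hence every mirror through $(o_1,o_2)$ bisects it.

Let $z$ be a regular point of $\partial\widetilde E$ lying over $\mathcal{R}$. Let $e$ be a unit vector at $z$ tangent to the orbit of one of the groups $O(m)$, $O(2)$. There is a bisecting mirror $\Pi$ through $z$ with normal $e$. If $0<|n\cdot e|<1$ then the doubled sets have an $m$-dimensional crease, contrary to (P.2). Thus $n\cdot e\in\{0,\pm1\}$.

If the orbit has dimension at least two then $n\cdot e=0$, since the possible $e$ form a connected set containing a vector orthogonal to $n$. If the orbit is a circle and $n=\pm e$ at $z$, the same holds at nearby boundary points by continuity. Then $\partial\widetilde E$ contains an open piece of $\Pi$, which is impossible. So $n$ is orthogonal to the orbits, and $\chi_{\widetilde E}$ depends only on $(x,y)$. \qed

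\begin{lemma}\label{arc}
Let $E$ be an invariant minimiser. Then $\partial E$ is generated by a single arc. This is a horizontal or vertical segment, or else we may reflect $\mathcal{R}$ so that $p,q>0$ on it. Each end of the arc meets a side of $\mathcal{R}$ orthogonally at a regular point, with one possible exception. If $K\leq0$ and $m\geq6$, the arc may end at the corner $(\pi,0)$, and in that case $\tan^2\theta\rightarrow1/\mu$ there.
\end{lemma}

\noindent{\em Proof.} Orbits over $\mathcal{R}$ have dimension $m$, and those over the open horizontal sides have dimension $m-1$. By (P.2) they are regular. At a boundary point over an open vertical side, a tangent cone has the form $\R\times C$, where $C\subset\R^{m+1}$ is an $O(m)$-invariant minimal cone. The equator is the only minimal parallel in $\Sp^m$, so $C$ is a hyperplane and the point is regular. At regular points over the sides, invariance forces orthogonality. A boundary point over a corner is singular, as the isotropy group there preserves no hyperplane.

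Let $\Gamma\subset\mathcal{R}$ be the generating curve and $\Gamma_0$ a component of $\Gamma\cap\{p\neq0\}$. As in (\ref{ground}),
\[
Q(p\psi\chi_{\Gamma_0})=\int_{\Gamma_0}wp^2(\psi'^2-\sigma\psi^2)\,ds.
\]
This is negative for a cut-off $\psi$ which removes small enough neighbourhoods of the corners, because points have zero capacity in $\partial E$. By (P.3) the set $\Gamma\cap\{p\neq0\}$ has at most one component. The same holds for $\Gamma\cap\{q\neq0\}$.

If $\Gamma$ had two components, then $p$ would vanish identically on one and $q$ on the other. These would be a horizontal and a vertical segment crossing $\mathcal{R}$, and they would intersect. If $\Gamma$ were a closed loop then $\{q\neq0\}$ would be disconnected. So $\Gamma$ is an arc. By analyticity each of $p,q$ either vanishes identically or has no zero on it. The signs are arranged by the reflections $x\mapsto\pi-x$ and, if $K>0$, $y\mapsto\ell-y$. If $K\leq0$ then $q>0$ already, because $E$ is bounded.

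A singular end requires $m\geq6$, and so $K\leq0$ in the cases we consider. Monotonicity then leaves only the corner $(\pi,0)$. A tangent cone there is generated by rays, and the only minimal ray has $q^2=\mu p^2$. The last assertion follows from the smooth convergence in (P.2). \qed

\medskip

Here and below we assume that $m=2$ whenever $K>0$. An \emph{undulary} is an arc $(x,y):(0,L)\rightarrow\mathcal{R}$ as in Lemma \ref{arc}, with $p,q>0$, along which $x$ increases from $0$ to $\pi$.

\begin{theorem}\label{types}
Each minimiser is one of the following:
\begin{itemize}
\item[(i)] a tube or, if $K>0$, a set $\{x<x_0\}$;
\item[(ii)] a rotational ball or, if $K>0$, the complement of one;
\item[(iii)] a set generated by an undulary, where for $K>0$ we may first exchange the factors and rescale.
\end{itemize}
\end{theorem}

\noindent{\em Proof.} For invariant minimisers this follows from Lemma \ref{arc} on listing the possible ends of the arc.

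Let $E$ be any minimiser and $\widetilde E$ as in Lemma \ref{reflect}. The regular part of $\partial\widetilde E$ is a connected analytic hypersurface. It stays connected when the singular set of $\partial E$ is removed; call the result $\Sigma$. The points having a neighbourhood in $\Sigma$ contained in $\partial E$ form a non-empty open subset of $\Sigma$. This subset is closed by analyticity. Hence $\partial\widetilde E\subset\partial E$. The perimeters are equal, so the boundaries coincide and $E=\widetilde E$. \qed

\section{Comparison results for the principal curvatures}

In this section and the next we suppose that a minimiser is generated by an undulary. The function $q$ is bounded away from zero on $(0,L)$. At a regular end, $c$, $k$ and $k_1$ are bounded. At a singular end, with $r:=L-s$,
\begin{equation}\label{cone}
A=O(r^{m-1}),\qquad w=O(r^m),\qquad c,\ k,\ k_1,\ 1/B=O(1/r).
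\end{equation}

If $K>0$, passing to the complement and reflecting both coordinates gives an undulary with mean curvature $-H$. So we may assume that $H\geq0$. If $K\leq0$, put $\beta:=\sqrt{-K}$ and note that $c>\beta$. By (\ref{flux}), $H\int wq\,ds=\int wc\,ds$, and therefore
\begin{equation}\label{Hbound}
H>\beta.
\end{equation}

Since $D=h-mk_1$, it follows from (\ref{basic}) that $D$ solves the linear equation
\begin{equation}\label{Deq}
D'+\Big(mq\cot x-\frac{\mu}{m}cp\Big)D=pq\Lambda,\qquad\Lambda:=m-\tau+\frac{ch}{mq}.
\end{equation}
In other words $(WD)'=Wpq\Lambda$, where $W:=B^{\mu/m}\sin^mx$. The product $WD$ tends to zero at both ends.

\begin{lemma}\label{source}
Suppose that $K\leq m$. Then $\Lambda\geq0$ at each point where $c>0$ and $D<0$.
\end{lemma}

\noindent{\em Proof.} By (\ref{basic}),
\begin{equation}\label{Lambdaprime}
\frac{\Lambda'}{p}=\tau\Big\{\frac{h}{mq}-\Big(2+\frac1m\Big)c\Big\}+\frac{cHk}{mq^2}.
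\end{equation}
We claim that $\Lambda'<0$ wherever $c>0$, $D<0$ and $\Lambda<0$. At such a point $k<h/m$. If $h\leq0$ the claim is clear from (\ref{Lambdaprime}). If $h>0$ then
\[
0<\frac{ch}{mq}<\tau-m\leq\min\{c^2,\tau\}.
\]
This gives $h<mcq$, $H<(m+1)cq$ and $k<\tau q/c$. The first term on the right of (\ref{Lambdaprime}) is then less than $-(1+1/m)c\tau$, and the second is less than $(1+1/m)c\tau$. The claim follows.

Suppose that the three inequalities hold at $s_1$. While they hold, $c$ increases and both $\Lambda$ and $WD$ decrease. So they hold throughout $[s_1,L)$, and $WD\leq(WD)(s_1)<0$ there. This is impossible, as $WD\rightarrow0$ at $L$. \qed

\begin{theorem}\label{comparison}
Suppose that $K\leq0$. Then $D\geq c(1-q)$ on $(0,L)$.
\end{theorem}

\noindent{\em Proof.} We first show that $D\geq0$. On a component of $\{D<0\}$ the function $WD$ is non-decreasing by Lemma \ref{source}, and it tends to zero at the left end-point. So there is no such component.

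Put $D_1:=D-c(1-q)=H-c-mk_1$. Using (\ref{basic}) and the identity $(1-q)\cot x=pk_1/(1+q)$,
\[
D_1'+\Big(mq\cot x-\frac{cpq}{1+q}\Big)D_1=\frac{pq}{1+q}\Lambda_1,\qquad\Lambda_1:=(1+q)\Big(m-\frac{\tau}{q}\Big)+c(c-H).
\]
The integrating factor $W_1:=\sin^mx\,\exp\big(-\int_0^scpq/(1+q)\big)$ is at most $\sin^mx$. So $W_1D_1$ tends to zero at both ends. We compute
\[
-\frac{\Lambda_1'}{p}=k\Big(m+\frac{\tau}{q^2}\Big)+\frac{2c\tau}{q}+H\tau.
\]
We claim that this is positive wherever $\Lambda_1<0$. Only the case $k<0$ needs proof. As $D\geq0$ we then have $0>mk\geq h>-cq$, and in particular $c>H$. The inequality $\Lambda_1<0$ now forces $\tau>mq$. Hence
\[
-k\Big(m+\frac{\tau}{q^2}\Big)\leq cq+\frac{c\tau}{mq}\leq\frac{2c\tau}{mq}<\frac{2c\tau}{q},
\]
which proves the claim.

Thus $\Lambda_1$ stays negative once it is negative. It follows that $W_1D_1$ is first non-decreasing and then non-increasing. As it vanishes at both ends, it is non-negative. \qed

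\section{Instability of undularies}

Integrals in this section are taken over $(0,L)$ with respect to $s$, unless another measure is shown. Define
\[
J:=-\tau p^2-\frac{h^2}{m}+\frac{\mu}{m}(cqh-HD),\qquad d\nu:=w\,\frac{p^2}{q^2}\,ds.
\]

\begin{proposition}\label{inequality}
It holds that $\int J\,d\nu\geq0$.
\end{proposition}

\noindent{\em Proof.} Choose $\psi$ with $\psi'=p/(Bq^2)$ and $\int wq^2\tau\psi=0$. Consider the second form in (\ref{ground}). It is negative on the constant function $1$, and $1$ and $\psi$ are orthogonal with respect to it. By (P.3) it is non-negative on $\psi$; that is,
\[
\int wq^2\tau\psi^2\leq N:=\int wq^2\psi'^2=\int w\tau\frac{p^2}{q^2}.
\]
At a singular end $\psi=O(|\log r|)$. By (\ref{cone}) the integrals converge, and cutting off at $r=\varepsilon$ changes the form by $O(\varepsilon^{m-1}\log^2\varepsilon)$. So (P.3) applies in this case too.

The function $Ap\psi$ vanishes at both ends. By (\ref{flux}) and the Cauchy--Schwarz inequality,
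\[
N=\int Ap\,\psi'=-\int Aqh\,\psi\leq\Big(\int wh^2\Big)^{1/2}\Big(\int wq^2\tau\psi^2\Big)^{1/2}.
\]
Hence $N\leq\int wh^2$. Next, (\ref{basic}) and (\ref{flux}) give
\[
\Big(\frac{wph}{q}\Big)'=w\Big\{h^2-\tau p^2+\frac{p^2}{q^2}(Hk-cqh)\Big\},
\]
and $wph/q$ vanishes at both ends. Therefore
\[
0\leq\int wh^2-N=\int\big(-\tau p^2+cqh-Hk\big)\,d\nu.
\]
The last integrand equals $J$, as $mk=h+\mu D$ and $H=h+cq$. \qed

\medskip

The term $cqh$ in $J$ has no sign. We remove it by means of the identity
\begin{equation}\label{null}
(AB_y\,j)'=w\Big\{c\Big(k\,j_\theta+\mu k_1\frac{q}{p}\,j\Big)+Kpj\Big\},
\end{equation}
which holds for any $C^1$ function $j=j(\theta)$.

\begin{proposition}\label{case1}
No minimiser is generated by an undulary if $K\leq0$.
\end{proposition}

\noindent{\em Proof.} Put
\[
j:=\frac{m}{p^\mu}\int_0^p\frac{t^{m+1}}{1-t^2}\,dt,\qquad\iota:=\frac{q^2j}{p^3}\in\Big(0,\frac{m}{m+2}\Big].
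\]
Then $j_\theta+\mu qj/p=mp^2/q$, so that $j_\theta=(m-\mu\iota)p^2/q$. Integrating (\ref{null}),
\[
\int\big\{cqh+\mu(1-\iota)cqD+K\iota p^2\big\}\,d\nu=0.
\]
Subtract $\mu/m$ times this from the inequality in Proposition \ref{inequality} to obtain
\begin{equation}\label{negative}
\int\Big\{\tau p^2+\frac{h^2}{m}+\frac{\mu}{m}Z\Big\}\,d\nu\leq0,\qquad Z:=\big(H+\mu(1-\iota)cq\big)D-\beta^2\iota p^2.
\end{equation}
As $m\geq2$ we have $\mu(1-\iota)\geq2\mu/(m+2)\geq\iota$. By (\ref{Hbound}), Theorem \ref{comparison} and the inequality $c>\beta$,
\[
\big(H+\mu(1-\iota)cq\big)D\geq\beta(1+\iota q)\cdot\beta(1-q)\geq\beta^2\iota p^2.
\]
So $Z\geq0$, and (\ref{negative}) is impossible. \qed

\medskip

When $K>0$ the undulary may cross the equator $\{c=0\}$ of $X$, and we no longer know the sign of $D$. A second exact derivative deals with the set $\{D<0\}$.

\begin{proposition}\label{case2}
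No minimiser is generated by an undulary if $m=2$ and $0<K\leq2$.
\end{proposition}

\noindent{\em Proof.} Put $d:=\max\{-D,0\}$ and $\eta:=1-q/2\geq1/2$. The Lipschitz functions
\[
G_1:=\tfrac14A\max\{B_y,0\}\,p^3\qquad\text{and}\qquad G_2:=-\frac{wpd\eta}{q}
\]
vanish at both ends. Define $T_i$ by $G_i'\,ds=T_i\,d\nu$. By (\ref{null}) and the identity $3k+k_1=2h+D$,
\[
T_1=\tfrac14cq^3(2h+D)+\tfrac14Kp^2q^2\quad\text{on }\{c>0\}.
\]
By (\ref{flux}) and (\ref{Deq}), $(wpD)'=w\{qD^2-\tfrac12cp^2D+p^2q\Lambda\}$. As $(\eta/q)'=pk/q^2$, it follows that
\[
T_2=\eta\Big\{\frac{q^2d^2}{p^2}+\frac{cqd}{2}+q^2\Lambda\Big\}-\frac{d(h-d)}{2}\quad\text{on }\{D<0\}.
\]
Outside the indicated sets $T_1$ and $T_2$ vanish a.e. Put $T:=J-T_1-T_2$. Then $\int T\,d\nu\geq0$ by Proposition \ref{inequality}. We obtain a contradiction by showing that $T\leq-Kp^2$ a.e.

\smallskip

\noindent{\em The case $c>0$.} Here
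\[
J-T_1\leq-\tau p^2-\frac{h^2}{2}+\frac{cqp^2h}{2}-\frac D2\Big(H+\frac{cq^3}{2}\Big).
\]
If $D\geq0$ then $T\leq-\tau p^2+c^2p^2/8\leq-Kp^2$. If $D<0$ then $\Lambda\geq0$ by Lemma \ref{source}. Substituting $H=h+cq$ and collecting terms,
\[
T\leq-\tau p^2+\Big\{\frac{cqp^2(h-d)}{2}-\frac{(h-d)^2}{2}\Big\}+\Big\{\frac{cqd}{2}\Big(1+\frac{q(1-q)}{2}\Big)-\frac{q^2d^2}{2p^2}\Big\}.
\]
The first bracket is at most $c^2p^2/8$ and the second is at most $(81/512)c^2p^2$. So again $T\leq-Kp^2$.

\smallskip

\noindent{\em The case $c\leq0$.} Put $e:=-cq$, so that $h=H+e\geq e\geq0$ and
\[
J=-\tau p^2-\tfrac12\big(h^2+eh+HD\big).
\]
If $D\geq0$ then $T=J\leq-Kp^2$. Suppose that $D<0$. As $K\leq2$ we have $q^2\Lambda\geq-e^2-eh/2$. Hence
\[
T\leq-\tau p^2-\frac{(h-d)^2}{2}-\frac{q^2d^2}{2p^2}-\frac{q}{4}e(h+d)+\eta e^2.
\]
By the Cauchy--Schwarz inequality, $(h-d)^2+q^2d^2/p^2\geq q^2h^2\geq q^2e^2$. Also $\tau p^2=Kp^2+e^2p^2/q^2$. Therefore
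\[
T\leq-Kp^2-e^2\Big\{\frac1{q^2}-2+\frac{3q}{4}+\frac{q^2}{2}\Big\}.
\]
Since $q^{-2}\geq3-2q$, the bracket is at least $1-5q/4+q^2/2$, which is positive. \qed

\medskip

The remaining range is treated by the balancing argument of Hersch \cite{Hersch}, whose use for stable surfaces of constant mean curvature is well known (cf. \cite{RR}).

\begin{proposition}\label{case3}
No minimiser is generated by an undulary if $m=2$ and $K\geq2$.
\end{proposition}

\noindent{\em Proof.} The boundary is a warped product of a circle, with warping function $B$, over the $2$-sphere $\Sigma_0$ with metric $ds^2+\sin^2x\,d\alpha^2$. Let $da$ be the area element of $\Sigma_0$. Its Gauss curvature is $q^2+kk_1$, and $q\,da=\sin x\,dx\,d\alpha$. Thus
\begin{equation}\label{GB}
\int(q^2+kk_1)\,da=4\pi=\int q\,da.
\end{equation}
By Hersch's lemma there is a conformal diffeomorphism $F:\Sigma_0\rightarrow\Sp^2\subset\R^3$ with $\int FB^{1/2}\,da=0$. The three functions $F_iB^{-1/2}$ have mean zero on the boundary. Apply (P.3) to each and add. As $|F|=1$ and $\int|\nabla F|^2\,da=8\pi$, we obtain with the help of (\ref{GB}) that
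\begin{equation}\label{hersch}
0\leq8\pi+\int\Big(\frac{c^2p^2}{4}-\omega\Big)da=\int\Big\{(2-K)q^2-D^2-p^2-c^2q^2+\frac{c^2p^2}{4}\Big\}da.
\end{equation}
Now $(Apc)'=A(cqh+\tau p^2)$ by (\ref{basic}) and (\ref{flux}). Hence
\[
\int\frac{c^2p^2}{4}\,da\leq\int\frac{\tau p^2}{4}\,da=-\int\frac{cqh}{4}\,da\leq\int\Big(c^2q^2+\frac{h^2}{64}\Big)da.
\]
Furthermore $h^2=D^2+4kk_1$, and $\int kk_1\,da=\int q(1-q)\,da\leq\int p^2\,da$ by (\ref{GB}). So the right-hand side of (\ref{hersch}) is at most
\[
\int\Big\{(2-K)q^2-\frac{63}{64}D^2-\frac{15}{16}p^2\Big\}da<0,
\]
a contradiction. \qed

\section{Proof of Theorems \ref{main1} and \ref{main2}}

Assume the hypotheses of either theorem. Propositions \ref{case1}, \ref{case2} and \ref{case3} cover every value of $K$, so they also apply after the factors have been exchanged. Alternative {\em (iii)} in Theorem \ref{types} therefore does not occur. It remains to find which of the other types is optimal at a given volume.

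A disc of area $t$ in $X$ has perimeter $\Psi(t)^{1/2}$, where $\Psi(t):=4\pi t-Kt^2$. Let $E$ be a tube or a rotational ball, and let $u(z)$ be the area of its section over $z\in\Sp^m$. Then $u\in W^{1,1}(\Sp^m)$ and
\begin{equation}\label{graph}
V(E)=|\Sp^m|\langle u\rangle,\qquad P(E)=|\Sp^m|\big\langle\sqrt{\Psi(u)+|\nabla u|^2}\,\big\rangle.
\end{equation}
The same formulas hold for the set with sections of area $\lambda u$, provided that $\lambda\max u<|X|$. Define
\[
R(t):=\frac{I(|\Sp^m|t)^2}{|\Sp^m|^2\,\Psi(t)}\qquad\text{for }0<t<|X|.
\]
The function $R$ is continuous and at most $1$, with equality precisely when the tube is a minimiser. Comparison with small geodesic balls shows that $R<1$ near $0$.

If $K>0$ then $R(|X|-t)=R(t)$. In this case the perimeter of a set $\{x<x_0\}$ is $K^{-1/2}$ times that of the tube of equal volume. Such a set can therefore minimise only if $K=1$, and it is then congruent to a tube.

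\begin{lemma}\label{nomin}
Suppose that a rotational ball or its complement is a minimiser of volume $|\Sp^m|t$. Then $R$ does not have a local minimum at $t$.
\end{lemma}

\noindent{\em Proof.} By the symmetry of $R$ we need only consider a ball. With $u$ as in (\ref{graph}), put
\[
C:=|\nabla u|^2-Ku^2,\qquad S_\lambda:=\sqrt{4\pi u+\lambda C},\qquad G(\lambda):=\langle S_\lambda\rangle^2
\]
for $\lambda$ near $1$. The competitor with sections of area $\lambda u$ shows that
\[
R(\lambda t)\,t\,(4\pi-K\lambda t)\leq G(\lambda),
\]
with equality at $\lambda=1$. On $\{u>0\}$ the ratio $C/S_\lambda^2$ is bounded, so we may differentiate under the integral. With all integrands set to zero off this set,
\[
2\,\frac{d^2G}{d\lambda^2}=\Big\langle\frac{C}{S_\lambda}\Big\rangle^2-\langle S_\lambda\rangle\Big\langle\frac{C^2}{S_\lambda^3}\Big\rangle\leq0.
\]
Equality would require $C/u$ to be constant. But $|\nabla u|^2=\Psi(u)\tan^2\theta$, so $C/u\rightarrow+\infty$ as $x\uparrow x_0$. Thus $G$ is strictly concave.

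If $R$ had a local minimum at $t$, the strictly concave function $G(\lambda)-R(t)\,t\,(4\pi-K\lambda t)$ would have one at $\lambda=1$. This is impossible. \qed

\begin{lemma}\label{interval}
Suppose that $\{R=1\}$ is non-empty. Then it is an interval, closed in $(0,|X|)$, with left end-point $t_*>0$. Moreover,
\begin{itemize}
\item[(i)] in its interior the tube is the only minimiser;
\item[(ii)] outside it each minimiser is as in Theorem \ref{types} {\em (ii)};
\item[(iii)] at $t_*$ there is a minimiser as in Theorem \ref{types} {\em (ii)}.
\end{itemize}
\end{lemma}

\noindent{\em Proof.} Item {\em (ii)} holds because tubes do not minimise where $R<1$. If $R<1$ somewhere between two points of $\{R=1\}$, then $R$ has a local minimum with value less than $1$. This contradicts {\em (ii)} and Lemma \ref{nomin}, so $\{R=1\}$ is an interval. Each of its interior points is a local minimum of $R$, and Lemma \ref{nomin} gives {\em (i)}.

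For {\em (iii)}, take minimisers with $t\uparrow t_*$ and with the same poles. Each generating arc meets both a horizontal and a vertical side of $\mathcal{R}$. By (P.4) a subsequence converges to an invariant minimiser with the same property. Its generating arc is not a segment, so it is of the required type. \qed

\medskip

\noindent{\em Proof of Theorem \ref{main2}.} By Lemma \ref{interval} it suffices to show that $R(t)=1$ for large $t$; we then take $v_*:=|\Sp^m|t_*$. For $K=0$ this is Theorem \ref{large}.

Let $K<0$, and let $u$ describe a minimiser with $\langle u\rangle=t$. The same function describes a set of the same volume in $\Sp^m\times\R^2$. By Minkowski's inequality and Theorem \ref{large},
\[
\big\langle\sqrt{\Psi(u)+|\nabla u|^2}\,\big\rangle^2\geq\big\langle\sqrt{4\pi u+|\nabla u|^2}\,\big\rangle^2+|K|t^2\geq\Psi(t)
\]
for large $t$. So $R(t)=1$. \qed

\medskip

\noindent{\em Proof of Theorem \ref{main1}.} We show that no rotational ball of volume $V(M)/2$ is a minimiser, using the Gaussian comparison of \cite{Barthe}.

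Compare the Gaussian measure of the square $[-z,z]^2$ with that of its circumscribed disc. This gives $(2\Phi(z)-1)^2<1-e^{-z^2}$ for $z>0$. Equivalently,
\begin{equation}\label{gauss}
t(1-t)\geq\frac{\pi}{2}\,\mathcal{U}(t)^2\qquad\text{on }[0,1],
\end{equation}
with equality only at $0$, $1/2$ and $1$. The normalised isoperimetric profile of $\Sp^2$ is $\sqrt{t(1-t)}$. As $K\leq1$, Theorem \ref{bobkov} applies with $a:=\sqrt{\pi K/2}$.

Let $E$ be a rotational ball of volume $V(M)/2$ and put $f:=u/|X|$. The function $f$ is continuous and non-constant. So by (\ref{graph}) and (\ref{gauss}),
\[
\frac{P(E)}{V(M)}=\big\langle\sqrt{Kf(1-f)+|\nabla f|^2}\,\big\rangle>\big\langle\sqrt{a^2\mathcal{U}(f)^2+|\nabla f|^2}\,\big\rangle\geq a\,\mathcal{U}(1/2)=\frac{\sqrt K}{2}.
\]
The right-hand side is the corresponding ratio for the tube. Thus neither $E$ nor its complement is a minimiser.

It follows that $R(|X|/2)=1$, and that $t_*\neq|X|/2$ by Lemma \ref{interval} {\em (iii)}. By symmetry $\{R=1\}=[t_*,|X|-t_*]$. The theorem now follows from Lemma \ref{interval} with $v_*:=4\pi t_*$. \qed

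\medskip

For two unit spheres we have $v_*>V(M)/4$. Indeed, the competitor with sections $u:=2\pi\max\{\sqrt2-1+\cos x,0\}$ has $\langle u\rangle=\pi$, and the Cauchy--Schwarz inequality on $\{u>0\}$ gives
\[
\big\langle\sqrt{\Psi(u)+|\nabla u|^2}\,\big\rangle^2\leq\Big(4\sqrt2-\frac83\Big)\pi^2<3\pi^2=\Psi(\pi).
\]

\end{document}
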